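\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Leb}{\mathscr L}
\newcommand{\e}{\varepsilon}
\newcommand{\dO}{d_\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\loc}{{\rm loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Critical integrability for the semigeostrophic equations]
{The critical integrability exponent\\ for the semigeostrophic equations\\
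in three dimensional convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global Eulerian weak solutions of the semigeostrophic equations in any bounded
convex domain of $\R^3$ when the initial dual density belongs to $L^p$ for some $p>2$, or merely
to $L^2\log^{10}L$. Neither a lower bound nor a decay condition is imposed on the density.
An explicit example shows that the exponent $2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

The semigeostrophic equations govern a stratified fluid whose motion is dominated by rotation.
In a container $\Omega\subset\R^3$ they relate the velocity $u_t$, the pressure $p_t$ and the
buoyancy $\partial_3p_t$ through
\[
(\partial_t+u_t\cdot\nabla)J\nabla p_t+\nabla p_t=-Ju_t+\partial_3p_t\,e_3,\qquad
(\partial_t+u_t\cdot\nabla)\partial_3p_t=0,\qquad \nabla\cdot u_t=0,
\]
where $Jx:=(-x_2,x_1,0)$ and $u_t$ is tangent to $\partial\Omega$. In terms of
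$P_t:=p_t+(x_1^2+x_2^2)/2$, this is
\begin{equation}\label{eq:SG}
\begin{cases}
\partial_t\nabla P_t+\nabla^2P_t\,u_t=J(\nabla P_t-x)&\text{in }\Omega\times(0,\infty),\\
\nabla\cdot u_t=0&\text{in }\Omega\times(0,\infty),\\
u_t\cdot\nu=0&\text{on }\partial\Omega\times(0,\infty).
\end{cases}
\end{equation}
The stability principle of Cullen and Purser asks $P_t$ to be convex, see \cite{Cu}.

From now on $\Omega$ is bounded, open and convex, $\overline\Omega\subset B(0,\dO)$, and
$\Leb_\Omega$ is the uniform probability measure on $\Omega$. For smooth solutions the
\emph{dual density} $\rho_t:=(\nabla P_t)_\sharp\Leb_\Omega$ obeys the \emph{dual problem}
\begin{equation}\label{eq:dual}
\partial_t\rho_t+\nabla\cdot(U_t\rho_t)=0,\qquad U_t(y)=J\bigl(y-\nabla P_t^*(y)\bigr),
\qquad (\nabla P_t)_\sharp\Leb_\Omega=\rho_t,
\end{equation}
where $P_t^*(y):=\sup_{x\in\Omega}(x\cdot y-P_t(x))$. By \cite{Mc1}, the last condition
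determines the convex function $P_t:\Omega\to\R$ up to a constant, even if $\rho_t$ has no finite
moments. We make $P_t$ vanish at a fixed point of $\Omega$ and call it the \emph{potential} of
$\rho_t$. A \emph{dual solution} is a narrowly continuous curve $(\rho_t)_{t\ge0}$ of probability
densities on $\R^3$ which satisfies \eqref{eq:dual} in the sense of distributions.

Dual solutions were constructed in \cite{BB,CG}, and Lagrangian solutions in physical space in
\cite{CF,FLN,FT}. These notions do not involve $u_t$. To recover the velocity one has to
differentiate $\nabla P_t^*$, since formally
\begin{equation}\label{eq:formal}
u_t=\bigl(\partial_t\nabla P_t^*+\nabla^2P_t^*\,U_t\bigr)\circ\nabla P_t ,
\end{equation}
and even for bounded densities the energy estimate of Loeper \cite{Lo} controls this expression
only as a measure. Ambrosio, Colombo, De Philippis and Figalli overcame the difficulty with the
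$W^{2,1}$ estimate of \cite{DF}, first on the $2$-dimensional torus \cite{ACDF1} and then in convex
domains of $\R^3$ \cite{ACDF2}. The main theorem of \cite{ACDF2} gives a global Eulerian solution
provided that
\begin{equation}\label{eq:old}
\rho_0\in L^\infty(\R^3),\qquad 1/\rho_0\in L^\infty_\loc(\R^3),\qquad
\rho_0(y)=O(|y|^{-K})\ \text{ for some }K>4 .
\end{equation}
The removal of the lower bound is raised there as an open problem. The $W^{2,1}$ estimate is
false without it \cite{Mo}, and the recent regularity results for \eqref{eq:SG} and
\eqref{eq:dual} in \cite{CGLWZ,MS} also concern densities bounded between positive constants.

Here we replace all three assumptions in \eqref{eq:old} by one integrability condition, which is
optimal up to a power of the logarithm. The notion of solution is that of \cite{ACDF2}, with
bounds that hold up to $t=0$. As in that paper, test functions vanish near $\partial\Omega$.

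\begin{definition}\label{def:weak}
Let $P\in L^\infty_\loc([0,\infty);W^{1,\infty}_\loc(\Omega))$, with $P_t$ convex for every $t$,
and let $u\in L^\infty_\loc([0,\infty);L^1_\loc(\Omega;\R^3))$. The pair $(P,u)$ is a
\emph{weak Eulerian solution} of \eqref{eq:SG} if $\nabla\cdot u_t=0$ in $\mathscr D'(\Omega)$ for
a.e.\ $t$ and, for all $\varphi\in C_c^\infty(\Omega\times[0,\infty))$,
\begin{equation}\label{eq:weak}
\int_0^\infty\!\!\int_\Omega\Bigl[\nabla P_t\,(\partial_t\varphi_t+u_t\cdot\nabla\varphi_t)
+J(\nabla P_t-x)\varphi_t\Bigr]dx\,dt+\int_\Omega\nabla P_0\,\varphi_0\,dx=0 .
\end{equation}
\end{definition}

Set $\Phi(s):=s^2\log^{10}(e+s)$. The hypothesis of the following theorem holds for every
probability density in $L^p(\R^3)$ with $2<p\le\infty$.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be bounded, open and convex, and let $\rho_0$ be a probability density on
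$\R^3$ with $\int\Phi(\rho_0)<\infty$.
\begin{enumerate}
\item[(i)] There is a dual solution starting from $\rho_0$ such that
$\int\Phi(\rho_t)\le\int\Phi(\rho_0)$ and $\|\rho_t\|_{L^p}\le\|\rho_0\|_{L^p}$ for all $t\ge0$
and $p\in[1,\infty]$.
\item[(ii)] Let $\rho_t$ be any dual solution for which $t\mapsto\int\Phi(\rho_t)$ is bounded on
bounded intervals, and let $P_t$ be its potential. Then there is a unique $u$ such that $(P,u)$ is
a weak Eulerian solution of \eqref{eq:SG}.
\item[(iii)] If moreover $t\mapsto\|\rho_t\|_{L^p}$ is bounded on bounded intervals for some
$p>2$, then $u\in L^\infty_\loc([0,\infty);L^q_\loc(\Omega))$, where $q>1$ depends only on $p$.
\end{enumerate}
\end{theorem}

The conclusion fails if the sign of the logarithmic exponent is reversed.

\begin{theorem}\label{thm:sharp}
There are a bounded convex open set $\Omega\subset\R^3$ and a compactly supported probability
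density $\rho_0$ with $\int\rho_0^2\log^{-10}(e+\rho_0)<\infty$, hence $\rho_0\in L^p$ for all
$1\le p<2$, such that:
\begin{enumerate}
\item[(i)] $\rho_t\equiv\rho_0$ is a dual solution, and it is the only one starting from $\rho_0$
for which $\rho_t(\cdot,y_3)$ is a rearrangement of $\rho_0(\cdot,y_3)$ for all $t$ and a.e.\ $y_3$;
\item[(ii)] for its potential, the first two equations in \eqref{eq:SG} have no distributional
solution $u\in L^1_\loc(\Omega\times I)$ on any open time interval $I$.
\end{enumerate}
\end{theorem}

\begin{remark}
The dual solutions used in \cite{ACDF2} are bounded, so Theorem~\ref{thm:main} applies to them.
By uniqueness, our velocity then coincides with the field \eqref{eq:formal} found there.
The two theorems leave open the borderline case $\rho_0\in L^2$, and we make no claim on the
uniqueness of $P$.
\end{remark}

The proof does not use Sobolev regularity for the Monge-Amp\`ere equation. At each time $u$ solves
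a linear div-curl system with coefficients $\nabla^2P$. In Section~\ref{sec:lin} we prove an $L^2$
estimate and a weak $L^1$ estimate for this system, both independent of $P$. The first comes from
a Bochner-Reilly identity. Identities of this kind are used by Letrouit and Manole \cite{LM} to
prove the Lipschitz stability of Brenier potentials (see also \cite{OA}); we need a version with a
curl term. The second adapts the idea of Ouyang, Spector and Stockdale \cite{OSS} of replacing the
Calder\'on-Zygmund decomposition by an obstacle problem.

The main step is in Section~\ref{sec:vel}. The curl of the Coriolis forcing is a multiple of the
horizontal area form. We use this to split the forcing, modulo gradients, into pieces adapted to
the sections of $P$, whose size is governed by a $2\times2$ minor of the Hessian of a smoothed
$P^*$. This minor is integrable on every horizontal plane, which explains the exponent $2$.
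The smoothing is the logarithmic Laplace transform, familiar from convex geometry and optimization
\cite{Kl,BE}. The two theorems are proved in Sections~\ref{sec:ex} and~\ref{sec:sharp}.

\section{The linearized Monge-Amp\`ere equation in convex sets of $\R^3$}\label{sec:lin}

In this section and the next one, $\partial\Omega$ is smooth, $P\in C^\infty(\overline\Omega)$,
and $H:=\nabla^2P$ is positive definite on $\overline\Omega$. We write $A:=H^{-1}$ and
$\|\cdot\|_2$ for the norm of $L^2(\Omega)$. For a vector field $W$ we set
\[
\|W\|_A^2:=\int_\Omega W\cdot AW\,dx,\qquad
\|dW\|_A^2:=\int_\Omega\bigl|A^{1/2}(\nabla W-\nabla W^T)A^{1/2}\bigr|_{HS}^2\,dx .
\]
Given $W\in L^2(\Omega;\R^3)$, let $\xi[W]\in H^1(\Omega)$ be the function with zero mean such that
\begin{equation}\label{eq:S}
\cS W:=A(W-\nabla\xi[W])\qquad\text{satisfies}\qquad
\int_\Omega\cS W\cdot\nabla\psi\,dx=0\quad\forall\,\psi\in H^1(\Omega).
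\end{equation}
The operator $\cS$ is linear, bounded on $L^2$, and vanishes on gradients. If $W$ is smooth on
$\overline\Omega$, then $\cS W$ is smooth, divergence-free and tangent to $\partial\Omega$.
Taking $\psi=\xi[W]$ gives the energy estimate
\begin{equation}\label{eq:energy}
\int_\Omega\cS W\cdot H\,\cS W\,dx\le\|W\|_A^2 .
\end{equation}
For a smooth solution of \eqref{eq:SG} one has $u=\cS(J\nabla P)-\cS(Jx)$.

\begin{lemma}[$L^2$ estimate]\label{lem:L2}
Let $W\in C^\infty(\overline\Omega;\R^3)$, $\zeta\in H^1(\Omega)$ and $g\in L^2(\Omega)$. Suppose
that $v:=A(W-\nabla\zeta)$ satisfies $\int v\cdot\nabla\psi=-\int g\psi$ for all
$\psi\in H^1(\Omega)$. Then, with $C=C(\dO)$,
\begin{equation}\label{eq:L2}
\|v\|_2\le C\bigl(\|g\|_2+\|dW\|_A\bigr).
\end{equation}
In particular $\|\cS W\|_2\le C\|dW\|_A$. Furthermore,
\begin{equation}\label{eq:xi}
\|\xi[W]\|_2\le C\|W\|_2 .
\end{equation}
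\end{lemma}

Inequality \eqref{eq:xi} is the infinitesimal form of the stability theorem of \cite{LM,OA}.

\begin{proof}
Any smooth field $v$ with $\nabla\cdot v=g$ satisfies
$\nabla\cdot((v\cdot\nabla)v-gv)=\tr((\nabla v)^2)-g^2$. Multiplying by a function $\eta$ and
integrating by parts twice, we get
\begin{equation}\label{eq:bochner}
\begin{split}
\int_\Omega\eta\bigl[\tr((\nabla v)^2)-g^2\bigr]
={}&\int_\Omega\bigl[v\cdot\nabla^2\eta\,v+2g\,v\cdot\nabla\eta\bigr]\\
&+\int_{\partial\Omega}\bigl[\eta\,\bigl((v\cdot\nabla)v-gv\bigr)\cdot\nu
-(v\cdot\nu)(v\cdot\nabla\eta)\bigr].
\end{split}
\end{equation}
In proving \eqref{eq:L2} we may assume by density that $g$ is smooth. Then $v$ is smooth and
tangent to $\partial\Omega$, and $((v\cdot\nabla)v)\cdot\nu=-v\cdot\nabla\nu\,v\le0$ on
$\partial\Omega$ by convexity. Differentiate $Hv=W-\nabla\zeta$. Since $\nabla^3P$ and
$\nabla^2\zeta$ are symmetric, $H\nabla v$ and $\nabla W$ have the same skew part. Moreover
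$\nabla v$ is similar to $A^{1/2}(H\nabla v)A^{1/2}$. Hence
\begin{equation}\label{eq:trace}
\tr((\nabla v)^2)\ge-\tfrac14\bigl|A^{1/2}(\nabla W-\nabla W^T)A^{1/2}\bigr|^2_{HS}.
\end{equation}
With $\eta=(\dO^2-|x|^2)/2$, identity \eqref{eq:bochner} gives
$\|v\|_2^2\le\dO^2(\|g\|_2^2+\|dW\|_A^2)+2\dO\|g\|_2\|v\|_2$, and \eqref{eq:L2} follows.

For \eqref{eq:xi}, write $\xi=\xi[W]$ and let $v=-A\nabla\zeta$ solve the problem in the statement
with data $0$ and $\xi$ in place of $W$ and $g$. By \eqref{eq:S} and \eqref{eq:L2},
\[
\|\xi\|_2^2=\int_\Omega A\nabla\zeta\cdot\nabla\xi=\int_\Omega A\nabla\zeta\cdot W
\le C\|\xi\|_2\|W\|_2.\qedhere
\]
\end{proof}

The same identity controls the part of the velocity due to $J\nabla P$, however large $\nabla P$ is.

\begin{lemma}[The rotating part]\label{lem:rot}
If $K\subset\Omega$ is compact and $\dist(K,\partial\Omega)\ge r>0$, then
$\|\cS(J\nabla P)\|_{L^2(K)}\le C(\dO,r)$.
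\end{lemma}

\begin{proof}
Since $J\nabla P=HJx-\nabla(Jx\cdot\nabla P)$, the field $v:=\cS(J\nabla P)-Jx$ is such that $Hv$
is a gradient. Thus $\tr((\nabla v)^2)\ge0$, as in \eqref{eq:trace}. Also $\nabla\cdot v=0$, and
$|v\cdot\nu|\le\dO$ on $\partial\Omega$. The function
\[
\eta(x):=\min\bigl\{(\dO^2-|x|^2)/2,\ \dO^2\dist(x,\partial\Omega)/r\bigr\}
\]
is concave in $\Omega$ and smooth near $\partial\Omega$, where it agrees with the second entry.
So \eqref{eq:bochner} is valid, with $\nabla^2\eta$ a nonpositive matrix-valued measure. Near $K$
we have $\nabla^2\eta=-Id$. Therefore
\[
\int_K|v|^2\le\int_{\partial\Omega}|\nabla\eta|\,(v\cdot\nu)^2\le 4\pi\dO^6/r.\qedhere
\]
\end{proof}

\begin{lemma}[Weak $L^1$ estimate away from the support]\label{lem:weak}
Let $W$ and $\theta$ be smooth on $\overline\Omega$, with $0\le\theta\le1$ and $\theta=1$ on
$\supp W$. Then
\[
s\,\bigl|\{\theta=0\}\cap\{|\cS W|>s\}\bigr|\le C(\dO)\,\|\nabla\theta\|_A\|W\|_A
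\qquad\forall\,s>0 .
\]
\end{lemma}

\begin{proof}
Let $G:=\{\theta=0\}$; we may suppose $|G|>0$. The convex functional
\[
\zeta\mapsto\tfrac12\|W-\nabla\zeta\|_A^2+s\int_G|\zeta|\,dx
\]
is coercive on $H^1(\Omega)$. Let $\zeta$ be a minimizer and $D:=G\cap\{\zeta\ne0\}$. The optimality
condition provides a function $g$, with $|g|\le s1_G$ and $g=s\operatorname{sign}\zeta$ on $D$,
such that
\begin{equation}\label{eq:EL}
\int_\Omega A(W-\nabla\zeta)\cdot\nabla\psi=\int_\Omega g\psi\qquad\forall\,\psi\in H^1(\Omega).
\end{equation}
The choice $\psi=\zeta$ shows that $\|\nabla\zeta\|_A\le\|W\|_A$. By elliptic regularity
$\zeta\in H^2_\loc(\Omega)$, so $\nabla\zeta$ and $\nabla^2\zeta$ vanish a.e.\ on $G\setminus D$.
As $W=0$ near $G$, it follows that $|g|=s1_D$ a.e.

Next take $\psi=(1-\theta)\tanh(\zeta/\e)$ in \eqref{eq:EL}. This function vanishes on the open
set $\{W\ne0\}$, and the term in which the derivative falls on $\tanh$ is nonpositive. Letting
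$\e\to0$ we obtain
\[
s|D|\le\int_\Omega|A\nabla\zeta\cdot\nabla\theta|\le\|\nabla\theta\|_A\|W\|_A .
\]
Finally, $v:=\cS W-A(W-\nabla\zeta)=-A\nabla(\xi[W]-\zeta)$ satisfies
$\|v\|_2^2\le C\|g\|_2^2=Cs^2|D|$ by Lemma~\ref{lem:L2}, and $v=\cS W$ a.e.\ on $G\setminus D$.
By Chebyshev's inequality, $|G\cap\{|\cS W|>s\}|\le(1+C)|D|$.
\end{proof}

\section{The smoothed dual potential and the integrability of the velocity}\label{sec:vel}

We keep the setting of Section~\ref{sec:lin}. Fix a nonempty compact set $K$ and numbers $r>0$,
$M\ge1$ such that $K+B(0,r)\subset\Omega$ and
\begin{equation}\label{eq:hyp}
|\nabla P|\le M\ \text{ on }K+B(0,r),\qquad\int_\Omega\det A\,\log^{10}(e+\det A)\,dx\le M .
\end{equation}
In this section $c,C>0$ depend only on $\dO$, $r$ and $M$. We put $\jb y:=(1+|y|^2)^{1/2}$ and
\begin{equation}\label{eq:tau}
\tau(N):=\int_{\{\det A>N\}}\det A\,dx\le M\log^{-10}(e+N),\qquad N\ge0 .
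\end{equation}

For $0<h\le1$ and $y\in\R^3$ define
\[
\phi_h(y):=h\log\int_\Omega e^{(x\cdot y-P(x))/h}\,dx,\qquad X_h:=\nabla\phi_h,\qquad
Q_h:=\nabla^2\phi_h,\qquad\Sigma_h:=(hQ_h)^{1/2}.
\]
The log-concave probability density $\pi_y(x):=e^{(x\cdot y-P(x)-\phi_h(y))/h}1_\Omega(x)$ has mean
$X_h(y)$ and covariance $\Sigma_h(y)^2$. Thus $Q_h>0$, and $X_h$ maps $\R^3$ injectively into
$\Omega$. Set
\[
\mu_h:=\bigl((Q_h)_{11}(Q_h)_{22}-(Q_h)_{12}^2\bigr)^{1/2},\qquad
|v|_y:=(v\cdot Q_h(y)v)^{1/2},\qquad Z_h:=h\,\partial_hX_h ,
\]
and consider the $1$-forms on $\R^3$
\[
\alpha_h:=JX_h\cdot dX_h,\qquad\omega_h:=2JZ_h\cdot dX_h .
\]
Because $J$ is skew,
\begin{equation}\label{eq:homotopy}
h\,\partial_h\alpha_h=\omega_h+d(JX_h\cdot Z_h).
\end{equation}

Let $f$ be the density of $z:=\Sigma_h(y)^{-1}(x-X_h(y))$ when $x$ has law $\pi_y$. It is
log-concave, with mean zero and identity covariance. Every such density on $\R^3$ satisfies
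\begin{equation}\label{eq:iso}
f(z)\le C_0e^{-c_0|z|}\ \text{ on }\R^3,\qquad f\ge c_0\ \text{ on }B(0,c_0),
\end{equation}
with absolute constants $c_0,C_0>0$; see \cite[Theorem 5.14]{LV} and \cite[Theorem 2]{KS}.
In particular
\begin{equation}\label{eq:mode}
\pi_y(x)\ge e^{-1}\sup\pi_y\quad\Longrightarrow\quad|\Sigma_h(y)^{-1}(x-X_h(y))|\le C .
\end{equation}

\begin{lemma}[Pointwise bounds]\label{lem:point}
For $0<h\le1$ and $y,v,w\in\R^3$, the following hold at $y$:
\begin{gather}
\mu_h\le\dO^2/h,\qquad Q_h\ge ch\jb y^{-2}Id,\qquad
\pm\partial_vQ_h\le Ch^{-1/2}|v|_y\,Q_h,\label{eq:Q}\\
|\partial_v\log\mu_h|+|\partial_v\log\jb y|\le Ch^{-1/2}|v|_y,\label{eq:log}\\
|\omega_h(v)|\le Ch^{1/2}\mu_h|v|_y,\qquad
|d\omega_h(v,w)|+|d\alpha_h(v,w)|\le C\mu_h|v|_y|w|_y.\label{eq:forms}
\end{gather}
\end{lemma}

\begin{proof}
We drop the index $h$. The first bound follows from $\Sigma^2\le\dO^2Id$. Let $x_*$ minimize
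$P(x)-x\cdot y$ on $\overline\Omega$, and let $B$ be a ball of radius $r$ centered in $K$. On $B$
this convex function exceeds its minimum by at most $a:=2\dO(M+|y|)$. With $s:=\min\{1,h/a\}$, it
exceeds its minimum by at most $h$ on the ball $(1-s)x_*+sB$. Then \eqref{eq:mode} gives
$\Sigma\ge csr\,Id\ge ch\jb y^{-1}Id$, which is the second bound.

Differentiating $\pi_y$ in $y$ and in $h$, we find
\begin{gather*}
\partial_v(\Sigma^2)=h^{-1}\Sigma\,\mathbb E\bigl[(\Sigma v\cdot z)\,z\otimes z\bigr]\Sigma,\qquad
Z=-\Sigma\,\mathbb E[z\log f(z)],\\
h\,\partial_h(\Sigma^2)=-\Sigma\Cov\bigl(z\otimes z,\log f(z)\bigr)\Sigma .
\end{gather*}
By \eqref{eq:iso}, $\mathbb E[(1+|z|^3)(1+|\log f(z)|)]\le C$. Since $|\Sigma v|=h^{1/2}|v|_y$, the
first formula completes the proof of \eqref{eq:Q}, and \eqref{eq:log} is a consequence of
\eqref{eq:Q}. Using $\partial_vX=\Sigma^2v/h$ and
$\partial_vZ=(h\,\partial_h(\Sigma^2)-\Sigma^2)v/h$, we also get
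\[
|\Sigma^{-1}Z|\le C,\qquad
|\Sigma^{-1}\partial_vX|+|\Sigma^{-1}\partial_vZ|\le Ch^{-1/2}|v|_y .
\]
For all $\zeta,\zeta'\in\R^3$ one has
$|J\Sigma\zeta\cdot\Sigma\zeta'|\le|\Sigma e_1\wedge\Sigma e_2||\zeta||\zeta'|=h\mu|\zeta||\zeta'|$.
This proves \eqref{eq:forms}, because
$d\omega(v,w)=2(J\partial_vZ\cdot\partial_wX-J\partial_wZ\cdot\partial_vX)$ and
$d\alpha(v,w)=2J\partial_vX\cdot\partial_wX$.
\end{proof}

We identify $1$-forms with vector fields, and write $\overline\omega:=H\,\omega(\nabla P)$ for the
pull-back of $\omega$ by $\nabla P$. Pull-backs are conveniently estimated with the measure
\[
m_h(F):=\int_{\{\nabla P\in F\}}\det\bigl(Id+Q_h(\nabla P)H\bigr)\,dx,
\qquad F\subset\R^3\text{ Borel}.
\]
If $\ell_1,\ell_2,\ell_3>0$ are the eigenvalues of $Q_h^{1/2}HQ_h^{1/2}$, the integrand is at least
$1+\sum_i\ell_i+\sum_{i<j}\ell_i\ell_j$. Hence $|\{\nabla P\in F\}|\le m_h(F)$. Computing in a basis
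of eigenvectors, we also see that for a smooth $1$-form $\omega$ supported in $F$,
\begin{equation}\label{eq:pull}
\begin{aligned}
|\omega(v)|\le a|v|_y\ \ \forall\,y,v&\quad\Longrightarrow\quad
\|\overline\omega\|_A^2\le a^2m_h(F),\\
|d\omega(v,w)|\le a|v|_y|w|_y\ \ \forall\,y,v,w&\quad\Longrightarrow\quad
\|d\overline\omega\|_A^2\le2a^2m_h(F).
\end{aligned}
\end{equation}

\begin{lemma}[Distribution of $\mu_h$]\label{lem:dist}
One has $m_h(\R^3)\le C$. For $\lambda,R\ge1$ and $N\ge0$, the set
$F_{\lambda,R}:=\{\mu_h\ge\lambda/4,\ \jb y\le4R\}$ satisfies
\begin{equation}\label{eq:dist}
\lambda\,m_h(F_{\lambda,R})\le C\Bigl(\frac{NR}{\lambda}+\sqrt{R\,\tau(N)}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Again we omit $h$ from $Q$, $\Sigma$, $X$ and $\mu$.

\smallskip
\emph{Step 1: Ellipsoids.} For a small $\e=\e(\dO,r,M)\in(0,c_0)$ let
\[
\cB(y):=\{y':|y'-y|_y<\e h^{1/2}\},\qquad\cE(y):=X(y)+\Sigma(y)B(0,\e/4).
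\]
Let $y+v\in\cB(y)$. By \eqref{eq:Q}, the function $g(s):=|v|_{y+sv}$ satisfies
$|g'|\le Ch^{-1/2}g^2$, so $g\le2\e h^{1/2}$ on $[0,1]$. Using \eqref{eq:Q} once more, for $\e$
small we get
\begin{equation}\label{eq:slow}
\tfrac12Q(y)\le Q(y')\le2Q(y),\qquad\tfrac12\jb y\le\jb{y'}\le2\jb y
\qquad\forall\,y'\in\cB(y).
\end{equation}
Consequently $\{y:y'\in\cB(y)\}$ lies between the dilates of $\cB(y')$ about $y'$ with ratios $1/2$
and $2$. It follows that
\begin{equation}\label{eq:overlap}
c\le\int_{\{y:\,y'\in\cB(y)\}}\frac{dy}{|\cB(y)|}\le C\qquad\forall\,y'\in\R^3.
\end{equation}
By the definitions, $|\cE(y)|=4^{-3}\det Q(y)\,|\cB(y)|$. Moreover
\begin{equation}\label{eq:incl}
\cE(y)\subset X(\cB(y)).
\end{equation}
Indeed, if $x\in\cE(y)$, then by \eqref{eq:slow} the function $y'\mapsto\phi_h(y')-x\cdot y'$ is
larger on $\partial\cB(y)$ than at $y$, so it has a critical point in $\cB(y)$.

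\smallskip
\emph{Step 2: Comparison of $m_h$ with $\det Q\,dy$.} Fix $y$. The map
$T(x):=x+Q(y)(\nabla P(x)-y)$ is injective, since $Q(y)^{-1}T$ is strictly monotone. If
$y':=\nabla P(x)\in\cB(y)$, then $x$ maximizes $\pi_{y'}$. By \eqref{eq:mode} and \eqref{eq:slow},
each of the vectors $x-X(y')$, $X(y')-X(y)$ and $Q(y)(y'-y)$ lies in $\Sigma(y)B(0,C)$. Hence
$T(x)$ belongs to a fixed dilate of $\cE(y)$. By \eqref{eq:slow} and the area formula,
\[
m_h(\cB(y))\le8\int_{\{\nabla P\in\cB(y)\}}\det\nabla T\,dx\le C\det Q(y)\,|\cB(y)| .
\]
For a Borel set $F$ let $F':=\{y:\cB(y)\cap F\ne\emptyset\}$. From \eqref{eq:overlap} and Fubini's
theorem,
\begin{equation}\label{eq:compare}
m_h(F)\le C\int_{\R^3}\frac{m_h(F\cap\cB(y))}{|\cB(y)|}\,dy\le C\int_{F'}\det Q\,dy .
\end{equation}
Since $\int\det Q\le|\Omega|$, this proves that $m_h(\R^3)\le C$.

\smallskip
\emph{Step 3: Square integrability of $\det Q$.} By \eqref{eq:iso}, the convex function $-\log f$
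has bounded gradient on $B(0,c_0/2)$. Its Hessian determinant therefore has bounded integral on
that ball. This determinant equals $\det(\Sigma H\Sigma/h)=\det Q(y)\det H$, so the mean of
$\det H$ on $\cE(y)$ is at most $C/\det Q(y)$. By Jensen's inequality,
\[
\det Q(y)\le\frac{C_1}{|\cE(y)|}\int_{\cE(y)}\det A\,dx .
\]
If $\det Q(y)>2C_1N$, the same holds with $2C_1$ in place of $C_1$ and with the integral restricted
to $\{\det A>N\}$. By \eqref{eq:incl}, $x\in\cE(y)$ implies $X^{-1}(x)\in\cB(y)$. Thus
\eqref{eq:overlap} gives
\begin{equation}\label{eq:tail}
\int_{\{\det Q>2C_1N\}}(\det Q)^2dy
\le C\int_{\{\det A>N\}}\det A(x)\int_{\{y:\,x\in\cE(y)\}}\frac{dy}{|\cB(y)|}\,dx\le C\tau(N).
\end{equation}

\smallskip
\emph{Step 4: Horizontal slices.} For fixed $y_3$, the map $(y_1,y_2)\mapsto(X_1,X_2)$ is the
gradient of a strictly convex function. It is injective, has Jacobian $\mu^2$, and takes values in
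a disc of radius $\dO$. Hence $\int_{\{|y_3|\le8R\}}\mu^2\,dy\le CR$. By \eqref{eq:slow} we have
$F'_{\lambda,R}\subset\{\mu\ge\lambda/8,\ |y|\le8R\}$, so $|F'_{\lambda,R}|\le CR/\lambda^2$.
Now \eqref{eq:compare}, \eqref{eq:tail} and the Cauchy-Schwarz inequality yield
\[
m_h(F_{\lambda,R})\le CN|F'_{\lambda,R}|+C\bigl(\tau(N)|F'_{\lambda,R}|\bigr)^{1/2},
\]
which implies \eqref{eq:dist}.
\end{proof}

\begin{lemma}[The velocity generated at one scale]\label{lem:scale}
For $0<h\le1$ one has $\|\cS\overline\alpha_h\|_2+\|\cS\overline\omega_h\|_2\le C/h$ and
\begin{equation}\label{eq:scale}
\|\cS\overline\omega_h\|_{L^1(K)}\le C\log^2(2/h)\,\bigl(h^{1/128}+\tau(h^{-1/32})^{1/3}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The $L^2$ bounds follow from Lemma~\ref{lem:L2}, \eqref{eq:forms} and \eqref{eq:pull}, because
$\mu_h\le C/h$ and $m_h(\R^3)\le C$.

Set $N:=h^{-1/32}$. Take a smooth partition of unity $(\chi_i)_{i\ge0}$ on $[0,\infty)$ with
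$\supp\chi_0\subset[0,2]$, $\supp\chi_i\subset[2^{i-1},2^{i+1}]$ for $i\ge1$, and
$|s\chi_i'(s)|\le C$. Then $\overline\omega_h=W_0+\sum_{i\ge1,\,j\ge0}W_{ij}$, where $W_0$ and
$W_{ij}$ are the pull-backs of
\[
\chi_0(\mu_h/N^2)\,\omega_h\qquad\text{and}\qquad\chi_i(\mu_h/N^2)\,\chi_j(\jb y)\,\omega_h .
\]
The sum is finite. By \eqref{eq:log}, the derivatives of the cut-off factors in the direction $v$
are bounded by $Ch^{-1/2}|v|_y$. Hence the localized forms still satisfy the bounds stated for
$\omega_h$ in \eqref{eq:forms}.

\smallskip
\emph{Step 1: Small values of $\mu_h$.} By \eqref{eq:pull} and Lemma~\ref{lem:L2},
$\|W_0\|_A\le Ch^{1/2}N^2$ and $\|\cS W_0\|_2\le CN^2$. Integrating $\partial_{kk}P$ along lines
parallel to $e_k$, for $k=1,2,3$, we find
\begin{equation}\label{eq:lap}
\int_{\{|\nabla P|\le R\}}\Delta P\,dx\le CR\qquad\forall\,R>0.
\end{equation}
The operator norm of $A$ satisfies $|A|\le(\Delta P)^2\det A$. So \eqref{eq:hyp} and \eqref{eq:lap}
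give $|K\cap\{|A|>L\}|\le CL^{-1/3}$ for every $L>0$. We use the $L^2$ bound on this set, and
\eqref{eq:energy} on the rest of $K$. With $L=h^{-3/4}$,
\begin{equation}\label{eq:low}
\|\cS W_0\|_{L^1(K)}\le CL^{-1/6}N^2+CL^{1/2}h^{1/2}N^2\le Ch^{1/16}.
\end{equation}

\smallskip
\emph{Step 2: Two weak $L^1$ bounds.} Fix $W=W_{ij}\ne0$, and put $\lambda:=2^iN^2$, $R:=2^j$,
$m:=m_h(F_{\lambda,R})$. Then $\lambda\le C/h$, and $\lambda m\le CR^{1/2}$ by \eqref{eq:dist} with
$0$ in place of $N$. By \eqref{eq:pull} and Lemma~\ref{lem:L2},
\begin{equation}\label{eq:piece}
\|W\|_A^2\le Ch\lambda^2m,\qquad\|\cS W\|_2^2\le C\lambda^2m\le Ch^{-2}.
\end{equation}
We claim that
\begin{equation}\label{eq:b}
b_{ij}:=\sup_{s>0}\,s\,\bigl|K\cap\{|\cS W|>s\}\bigr|
\le C\min\bigl\{\lambda m,\ (\lambda m/R)^{1/2}\bigr\}.
\end{equation}
Let $\beta:\R\to[0,1]$ be smooth, with $\beta=0$ on $(-\infty,1/4]$ and $\beta=1$ on $[1/2,\infty)$.

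For the first bound, let $\theta$ be the composition of
$\beta(\mu_h/\lambda)\bigl(1-\beta(\jb y/(8R))\bigr)$ with $\nabla P$. Then $\theta=1$ on $\supp W$
and $|\{\theta>0\}|\le m$. Also $\|\nabla\theta\|_A^2\le Cm/h$ by \eqref{eq:log} and
\eqref{eq:pull}. Lemma~\ref{lem:weak} gives $s|\{|\cS W|>s\}|\le sm+C\lambda m$, which is enough
for $s\le\lambda$. For $s>\lambda$ we use Chebyshev's inequality and \eqref{eq:piece}.

If $R\le4(1+M)$, then $\lambda m\le C$ and the second bound follows from the first. Otherwise take
$\theta:=\beta(\jb{\nabla P}/R)$. This function equals $1$ on $\supp W$ and vanishes on $K$, and
$\|\nabla\theta\|_A^2\le C/R$ by \eqref{eq:lap}. Since $\|W\|_A^2\le C\lambda m$,
Lemma~\ref{lem:weak} completes the proof of \eqref{eq:b}.

\smallskip
\emph{Step 3: Summation.} Integrate $s\mapsto|K\cap\{|\cS W|>s\}|$, using the trivial bound for
$s<h/R$, the $L^2$ bound in \eqref{eq:piece} for $s>R/h^3$, and the definition of $b_{ij}$ in
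between. This gives
\[
\|\cS W_{ij}\|_{L^1(K)}\le Ch/R+Cb_{ij}\log(2R/h).
\]
Let $\kappa:=N^{-1/2}+\tau(N)^{1/2}$. If $R\le N$, then \eqref{eq:dist} and $\lambda\ge N^2$ give
$\lambda m\le C\kappa R^{1/2}$. Hence, by \eqref{eq:b},
\[
b_{ij}\le C\min\{\kappa R^{1/2},\kappa^{1/2}R^{-1/4}\}\ \text{ if }R\le N,\qquad
b_{ij}\le CR^{-1/4}\ \text{ if }R>N.
\]
The sum of this minimum over dyadic $R$ is at most $C\kappa^{2/3}$, as one sees by splitting at
$R=\kappa^{-2/3}$. So, for each $i$,
\[
\sum_j\|\cS W_{ij}\|_{L^1(K)}\le C\log(2/h)\,\bigl(N^{-1/4}+\tau(N)^{1/3}\bigr).
\]
At most $C\log(2/h)$ values of $i$ occur. Together with \eqref{eq:low}, this proves
\eqref{eq:scale}.
\end{proof}

\begin{proposition}[Equi-integrability of the velocity]\label{prop:main}
Under \eqref{eq:hyp}, the field $u:=\cS(J(\nabla P-x))$ satisfies
\begin{equation}\label{eq:equi}
\int_E|u|\,dx\le C\log^{-1/3}\bigl(2+1/|E|\bigr)\qquad\text{for every Borel set }E\subset K .
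\end{equation}
If also $\int_\Omega(\det A)^{p-1}\le M$ for some $p\in(2,\infty)$, then
$\|u\|_{L^q(K)}\le C(\dO,r,M,p)$ for some $q=q(p)>1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rot} it suffices to consider $\cS(Jx)$. Let $x_h:=X_h\circ\nabla P$, so that
$\overline\alpha_h=(\nabla x_h)^TJx_h$. As $h\to0$, the measure $\pi_{\nabla P(x)}$ concentrates at
$x$, so $x_h\to x$ pointwise and boundedly. The Brascamp-Lieb inequality \cite{BL} gives
$Q_h\le\mathbb E[A]\le(\max|A|)\,Id$. Thus, for our fixed $P$, the matrices $\nabla x_h$ are
uniformly bounded and converge weakly to $Id$. It follows that
$\overline\alpha_h\rightharpoonup Jx$, and hence $\cS\overline\alpha_h\rightharpoonup\cS(Jx)$, in
$L^2$.

Since $\cS$ vanishes on gradients, \eqref{eq:homotopy} gives
$h\,\partial_h\cS\overline\alpha_h=\cS\overline\omega_h$. By weak lower semicontinuity,
\begin{equation}\label{eq:rep}
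\|\cS(Jx)-\cS\overline\alpha_\delta\|_{L^q(K)}
\le\int_0^\delta\|\cS\overline\omega_h\|_{L^q(K)}\frac{dh}h
\qquad\text{for }0<\delta\le1,\ 1\le q\le2 .
\end{equation}
By \eqref{eq:tau} and \eqref{eq:scale}, $\|\cS\overline\omega_h\|_{L^1(K)}\le C\log^{-4/3}(2/h)$.
Therefore
\[
\int_E|\cS(Jx)|\le C|E|^{1/2}/\delta+C\log^{-1/3}(2/\delta),
\]
and the choice $\delta=\min\{1,|E|^{1/4}\}$ proves \eqref{eq:equi}.

Under the additional assumption $\tau(N)\le MN^{2-p}$, so
$\|\cS\overline\omega_h\|_{L^1(K)}\le Ch^\gamma$ for some $\gamma=\gamma(p)>0$. Interpolation with
the $L^2$ bound gives $\|\cS\overline\omega_h\|_{L^q(K)}\le Ch^{\gamma(2/q-1)-(2-2/q)}$. The
exponent is positive for $q>1$ close to $1$, and we conclude by \eqref{eq:rep} with $\delta=1$.
\end{proof}

\section{From dual solutions to Eulerian solutions}\label{sec:ex}

We return to a general convex $\Omega$ and record two standard facts.

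The first is the stability of potentials. Suppose $(\nabla P)_\sharp\Leb_\Omega=\rho$,
$B(x_0,r)\subset\Omega$ and $y_0\in\partial P(x_0)$. By monotonicity $|\nabla P|\ge|y_0|/2$ on a
fixed fraction of $B(x_0,r)$, so
\begin{equation}\label{eq:lip}
\rho\bigl(\{|y|\ge|y_0|/2\}\bigr)\ge c(\dO)\,r^3 .
\end{equation}
Thus the potentials of a tight family of densities are locally equi-Lipschitz. Together with the
uniqueness theorem of \cite{Mc1}, this has the following consequence. If convex sets $\Omega_n$
converge to $\Omega$ in the Hausdorff distance and $\rho^n\to\rho$ narrowly, then the potentials
converge locally uniformly in $\Omega$, their conjugates converge locally uniformly in $\R^3$, and
the gradients of both converge a.e.

The second concerns test functions. Given a dual solution, write $U_t=Jy+b_t$, where
$b_t:=-J\nabla P_t^*$ and $|b_t|\le\dO$. The operator $Jy\cdot\nabla$ annihilates radial cut-off
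functions. Hence
\begin{equation}\label{eq:test}
\frac d{dt}\int\varphi\,\rho_t\,dy=\int\nabla\varphi\cdot(Jy+b_t)\,\rho_t\,dy
\end{equation}
for every smooth $\varphi$ such that $\varphi$, $\nabla\varphi$ and $Jy\cdot\nabla\varphi$ are
bounded. Radial choices of $\varphi$ give
\begin{equation}\label{eq:tight}
\rho_t(\{|y|>2L\})\le\rho_0(\{|y|>L\})+2\dO t/L\qquad\forall\,L>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: The dual solution.} Let $\rho_0^k:=c_k\min\{\rho_0,k\}1_{B(0,k)}$, where $c_k\to1$
normalizes the mass. Bounded compactly supported data admit global bounded dual solutions
$\rho_t^k$, see \cite{BB,CG,CF}. Their velocities are divergence-free and locally $BV$, so each
$\rho^k_t$ is a rearrangement of $\rho_0^k$ by \cite{Am}. By \eqref{eq:test} and \eqref{eq:tight},
a subsequence converges narrowly, locally uniformly in $t$, to a continuous curve $\rho_t$.
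Since $\int\Phi(\rho_t^k)\to\int\Phi(\rho_0)$, the convergence is weak in $L^1$ for every $t$, and
the bounds in (i) follow by convexity. The fields $b^k_t$ are bounded and converge a.e.\ to $b_t$.
So we can pass to the limit in \eqref{eq:dual}, and (i) is proved.

\smallskip
\emph{Step 2: Regularization.} Let now $\rho_t$ be as in (ii). Take a radial mollifier $\sigma_n$
supported in $B(0,1/n)$, and let $k_n$ be its product with a time mollifier supported in
$(-1/n,0)$. By \eqref{eq:tight} there is $L_n\ge n$ with
\[
\|\sigma_n\|_\infty\sup_{t\le n+1}\rho_t(\{|y|>L_n\})\le1 .
\]
Let $\Gamma_n:\R^3\to B(0,L_n+1)$ be a smooth $1$-Lipschitz map which commutes with rotations and
is the identity on $B(0,L_n)$. On $D_n:=B(0,L_n+3)$ define $\rho^n$ and $b^n$ by
\[
\rho^n:=\Bigl(1-\frac1n\Bigr)k_n*(\Gamma_n)_\sharp\rho+\frac1{n|D_n|},\qquad
\rho^nb^n:=\Bigl(1-\frac1n\Bigr)k_n*(\Gamma_n)_\sharp(\rho\,\nabla\Gamma_n\,b),
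\]
and extend them by zero. They are smooth on $\overline D_n\times[0,\infty)$, where $\rho^n>0$ and
$|b^n|\le\dO$. All these operations commute with rotations, so \eqref{eq:test} holds for
$(\rho^n,b^n)$ and every $\varphi\in C^\infty(\overline D_n)$.

Fix $T>0$ and let $n\ge T$. By construction $\rho^n\to\rho$ and $\rho^nb^n\to\rho b$ in
$L^1(\R^3\times(0,T))$, and $\rho^n_t\to\rho_t$ narrowly for every $t$. The family
$\{\rho_t^n:t\le T\le n\}$ is tight. Moreover $\rho^n_t\le(k_n*\rho)_t+g^n_t$ with
$0\le g^n_t\le2$ and $\int g^n_t\le2$. By Jensen's inequality $\int\Phi(\rho^n_t)$ is bounded
uniformly for $t\le T\le n$. In case (iii), where we may assume $p<\infty$, so is
$\|\rho^n_t\|_{L^p}$.

Choose smooth uniformly convex sets $\Omega_n\Subset B(0,\dO)$ converging to $\Omega$, and let
$P_t^n$ be the potential of $\rho^n_t$ on $\Omega_n$. For smooth positive densities on smooth
uniformly convex domains, the potential is smooth and uniformly convex up to the boundary
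\cite{Ca,Ur}. It depends smoothly on $t$ by the implicit function theorem, the linearization being
a Neumann problem (compare \cite[Lemma 3.3]{ACDF2}). Let $A^n_t$, $\cS^n_t$, $\xi_t^n$ be the
objects of Section~\ref{sec:lin} associated with $P_t^n$, and set
\[
u_t^n:=\cS_t^n\bigl(J(\nabla P^n_t-x)\bigr).
\]
We have $\det A_t^n=|\Omega_n|\,\rho_t^n\circ\nabla P^n_t$, so for every Borel $G\ge0$
\[
\int_{\Omega_n}G(\det A^n_t)\,dx=|\Omega_n|\int_{D_n}\rho_t^n\,G(|\Omega_n|\rho_t^n)\,dy .
\]
By this and \eqref{eq:lip}, for each compact $K\subset\Omega$ the hypotheses of
Proposition~\ref{prop:main} hold uniformly for $t\le T$ and $n$ large. By \eqref{eq:equi}, the
Dunford-Pettis theorem and a diagonal argument, a subsequence of $u^n$ converges weakly in
$L^1(K\times(0,T))$, for all $K$ and $T$, to some $u\in L^\infty_\loc([0,\infty);L^1_\loc(\Omega))$.
Clearly $\nabla\cdot u_t=0$ for a.e.\ $t$. In case (iii) the $L^q$ bound passes to the limit.

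\smallskip
\emph{Step 3: The equation.} Differentiate $\int\varphi(\nabla P_t^n)\,d\Leb_{\Omega_n}
=\int\varphi\rho^n_t$ in time and use \eqref{eq:test}. With $\psi:=\varphi\circ\nabla P^n_t$, which
is an arbitrary smooth function on $\overline\Omega_n$, we obtain
\[
\int_{\Omega_n}A^n_t\bigl(J\nabla P^n_t+b_t^n\circ\nabla P^n_t-\nabla\partial_tP^n_t\bigr)
\cdot\nabla\psi\,dx=0 .
\]
Let $E_t^n:=b_t^n\circ\nabla P_t^n+Jx$. By \eqref{eq:S}, $\partial_tP^n_t$ equals
$\xi^n_t[J(\nabla P^n_t-x)]+\xi_t^n[E^n_t]$ up to a constant. In other words,
\begin{equation}\label{eq:approx}
\partial_t\nabla P^n_t+\nabla^2P^n_t\,u^n_t=J(\nabla P^n_t-x)+\nabla\xi^n_t[E^n_t].
\end{equation}
We have $|E^n_t|\le2\dO$ and
\begin{multline*}
\int|E^n_t|\,d\Leb_{\Omega_n}=\int|b_t^n+J\nabla P_t^{n*}|\,\rho^n_t\\
\le\|\rho^n_tb^n_t-\rho_tb_t\|_{L^1}+\dO\|\rho^n_t-\rho_t\|_{L^1}
+\int|\nabla P^{n*}_t-\nabla P^*_t|\,\rho_t .
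\end{multline*}
The right-hand side tends to $0$ in $L^1(0,T)$. Hence $\int_0^T\|E^n_t\|^2_{L^2(\Omega_n)}dt\to0$.
By \eqref{eq:xi}, the same is true for $\xi^n_t[E^n_t]$.

Now test \eqref{eq:approx} with $\varphi\in C^\infty_c(\Omega\times[0,\infty))$ and integrate by
parts, using $\nabla\cdot u^n_t=0$. The contribution of the last term tends to zero. On
$\supp\varphi$ the gradients $\nabla P^n_t$ are uniformly bounded, and for every $t\ge0$ they
converge a.e.\ to $\nabla P_t$. Since $u^n$ converges weakly in $L^1$, Egorov's theorem allows us
to pass to the limit in the product. This gives \eqref{eq:weak}.

\smallskip
\emph{Step 4: Uniqueness of the velocity.} Let $u$ and $u'$ be two velocities for the same $P$.
For a.e.\ $t$, the field $w:=u_t-u_t'$ satisfies $\nabla\cdot w=0$ and
$\nabla\cdot(\partial_kP_t\,w)=0$ for $k=1,2,3$. Almost every $x_0\in\Omega$ is a Lebesgue point of
$w$ at which, by Alexandrov's theorem,
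\[
\nabla P_t(x)=\nabla P_t(x_0)+H_0(x-x_0)+o(|x-x_0|).
\]
Since $\rho_t$ is absolutely continuous, $H_0$ is invertible for a.e.\ $x_0$, see
\cite[Theorem 4.4]{Mc2}. If $\varphi_\e$ is a standard mollifier centered at $x_0$, then
\[
0=\int\bigl(\nabla P_t-\nabla P_t(x_0)\bigr)\,w\cdot\nabla\varphi_\e\,dx
\longrightarrow-H_0\,w(x_0)\qquad\text{as }\e\to0 .
\]
Therefore $w=0$ a.e.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $a(s):=e^{-1/|s|}$ for $0<|s|\le1/4$, and $a(0):=0$. This function is even, smooth and strictly
convex, with
\[
\tfrac12s^{-4}a(s)\le a''(s)=(1-2|s|)s^{-4}a(s)\le s^{-4}a(s).
\]
Write $x=(x',x_3)$ and $g(x'):=2-|x'|^2$, and define
\[
\Omega:=\{|x'|<1,\ |x_3|<a'(1/4)\,g(x')\},\qquad
P(x):=\max_{|s|\le1/4}\bigl(sx_3-a(s)g(x')\bigr).
\]
Since $g$ is concave, both $\Omega$ and $P$ are convex. The maximizer is determined by
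$x_3=a'(s)g(x')$, and $(x',s)\in\{|x'|<1\}\times(-1/4,1/4)$ are coordinates on $\Omega$. In these
coordinates
\[
y=\nabla P(x)=(2a(s)x',s),\qquad dx=a''g\,dx'ds,\qquad dy=4a^2\,dx'ds .
\]
So $P$ is smooth, with invertible Hessian, in $\{x_3\ne0\}$, and $(\nabla P)_\sharp\Leb_\Omega$ has
the density
\[
\rho_0(y)=\frac{a''(y_3)}{4|\Omega|\,a(y_3)^2}\Bigl(2-\frac{|y'|^2}{4a(y_3)^2}\Bigr)
\qquad\text{on }\{|y'|<2a(y_3),\ |y_3|<1/4\},
\]
with $\rho_0=0$ elsewhere. On this set $\rho_0$ is comparable to $y_3^{-4}e^{1/|y_3|}$. Hence
\[
\int\rho_0^2\log^{-10}(e+\rho_0)\,dy\le C\int_{-1/4}^{1/4}s^{-8}\,s^{10}\,ds<\infty .
\]

Where $\rho_0>0$, the dual velocity is the bounded field $U=(1-1/(2a(y_3)))Jy$. Integrating along
horizontal circles we get $\nabla\cdot(\rho_0U)=0$, so $\rho_t\equiv\rho_0$ is a dual solution.
Let $\rho_t$ be another one with the rearrangement property in (i). Its support stays bounded on
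bounded time intervals, since the radial component of $U_t$ is at most $\dO$. As $\Omega$ is
invariant under rotations about the vertical axis,
\[
\frac d{dt}\int|y'|^2\rho_t\,dy=-2\int Jx\cdot\nabla P_t\,d\Leb_\Omega=0 .
\]
Each slice $\rho_0(\cdot,y_3)$ is radially nonincreasing, so among its rearrangements it is the
unique minimizer of the second moment. Thus $\rho_t=\rho_0$, which proves (i).

Suppose that $u\in L^1_\loc(\Omega\times I)$ solves the first two equations in \eqref{eq:SG} with
$P_t\equiv P$. In $\{x_3\ne0\}$ the product rule applies and gives
\[
\nabla^2P\,u=J(\nabla P-x)=(2a(s)-1)Jx .
\]
By axial symmetry $\nabla^2P\,Jx=J\nabla P=2a(s)Jx$. Hence $u=(1-1/(2a(s)))Jx$ a.e., and
$|u|\ge|x'|/(4a(s))$. On the compact set $K:=\{|x'|\le1/2,\ |s|\le1/8\}\subset\Omega$ we obtain,
for a.e.\ $t\in I$,
\[
\int_K|u_t|\,dx\ge c\int_0^{1/8}\frac{a''(s)}{a(s)}\,ds\ge\frac c2\int_0^{1/8}s^{-4}\,ds=\infty .
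\]
This contradiction proves (ii).
\end{proof}

\end{document}
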